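\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}

\title[Repeated eigenvalues of a sparse random graph]{Repeated eigenvalues of a sparse random graph and level sets of eigenvectors}
\author{Claude}
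\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_n$ be the adjacency matrix of $G(n,p)$, where $p\le 1/2$ and the average degree $k=np$ is at least a large absolute constant. When $k$ is bounded, a positive fraction of the eigenvalues of $A_n$ are repeated. We prove that every such repetition has a local cause: with high probability, the eigenspace of each repeated eigenvalue is spanned by vectors with at most $3k^{-1}\log n$ nonzero entries. This bound is optimal up to a constant factor. The theorem gives the exact multiplicity of all eigenvalues at once, which for bounded $k$ was previously available only at the eigenvalue $0$. As a corollary, the proportion of distinct eigenvalues converges to the non-atomic mass of the limiting spectral measure. The main step is to show that an eigenvector of large support has mostly distinct entries.
\end{abstract}

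\maketitle

\section{Introduction}

Let $A_n$ be the adjacency matrix of the Erd\H{o}s--R\'enyi graph $G(n,p)$, and write $k=np$ for the average degree. We study exact coincidences in the spectrum of $A_n$ when $k$ is small, and above all when $k$ is bounded.

In dense models such coincidences do not occur. Answering a question of Babai, Tao and Vu \cite{TV} showed that the spectrum is simple with high probability, and quantitative versions were found in \cite{NTV,CJMS}. Motivated by a conjecture in \cite{Vu}, Han \cite{Han} went on to exclude repeated singular values of a symmetric sign matrix away from the origin and the edge. For sparse graphs, simplicity of the spectrum was proved by Luh and Vu \cite{LV} for $k\ge n^{\delta}$, and by Lopatto and Luh \cite{LL} for $k\ge C(\log n)^{7+\delta}$.

For bounded $k$ the spectrum is very far from simple. Each finite tree occurs linearly many times as a component. So every tree eigenvalue, that is, every totally real algebraic integer \cite{S15}, has multiplicity of order $n$. The giant component has the same degeneracies, carried for instance by pairs of identical pendant trees \cite{CCFST}. In this regime Babai's question takes the following form.

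\begin{question}\label{q}
Is every repeated eigenvalue of $G(n,p)$ accounted for, with its full multiplicity, by eigenvectors of small support?
\end{question}

The eigenvalue $0$ has been studied in depth. Costello and Vu \cite{CV} showed that the corank comes from small dependencies when $k$ is of order $\log n$. Bordenave, Lelarge and Salez \cite{BLS} found the corank up to $o(n)$ for fixed $k$. Exact descriptions were then obtained by DeMichele, Glasgow and Moreira \cite{DGM} for $k\to\infty$ and by Glasgow, Kwan, Sah and Sawhney \cite{GKSS} for bounded $k$; see also \cite{FKSS}. For other eigenvalues and bounded $k$, the results we know determine multiplicities only up to $o(n)$ \cite{ATV,S20}. They do not exclude a double eigenvalue anywhere in the spectrum.

The difficulty is that all eigenvalues have to be treated together. Methods designed for the rank use a value $\lambda$ fixed in advance, whereas most eigenvalues are algebraic numbers that depend on the whole graph. The usual alternative is to delete a vertex and show that its column is orthogonal to no eigenvector of the minor. This needs an anticoncentration bound of order $1/n$ from a column with a bounded number of nonzero entries, which is out of reach of the net arguments in \cite{LV,LL}.

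Our main results answer Question \ref{q} once the average degree exceeds an absolute constant.

\begin{theorem}\label{main}
There is an absolute constant $k_0$ with the following property. Let $k_0\le k=np\le(\log n)^8$ and $L=3k^{-1}\log n$. With high probability, every eigenvalue $\lambda$ of $A_n$ is of one of two types.
\begin{enumerate}
\item \emph{Local:} the eigenspace of $\lambda$ is spanned by vectors with at most $L$ nonzero entries.
\item \emph{Global:} $\lambda$ is simple, and its eigenvector takes at least $(1-2k^{-1/100})n$ distinct values.
\end{enumerate}
Moreover, every local eigenvalue is an eigenvalue of a tree or unicyclic graph on at most $L$ vertices.
\end{theorem}

For $(\log n)^8\le k\le n/2$ the spectrum is simple with high probability by \cite{LL}. So the answer to Question \ref{q} is affirmative throughout the range $k_0\le k\le n/2$.

\begin{theorem}\label{main2}(Prescribed locations)
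There is an absolute constant $c>0$ such that the following holds in the setting of Theorem \ref{main}. For any deterministic set $\Lambda\subset\R$ with $|\Lambda|\le n^c$, with high probability no global eigenvalue lies in $\Lambda$.
\end{theorem}

In particular, for any prescribed $\lambda$, the multiplicity of $\lambda$ equals the dimension of the span of its eigenvectors with at most $L$ nonzero entries. There is no error term.

\begin{remark}(On the parameters)
The order of $L$ cannot be reduced. If $t\le(1-\epsilon)k^{-1}\log n$, then many components are paths on $t$ vertices. When $t+1$ is an odd prime, the repeated eigenvalue $2\cos(\pi/(t+1))$ has algebraic degree $t/2$, so each of its eigenvectors has at least $t/2$ nonzero entries.

Some lower bound on $k$ is expected to be necessary. Bauer and Golinelli \cite{BG} found, by partly non-rigorous methods, that the kernel has an extensive delocalized part for average degrees between about $1.42$ and $3.15$. Our $k_0$ is very large, and we do not determine the optimal value.
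\end{remark}

\begin{remark}(Comparison with the dense case)
The argument is algebraic and gives no useful lower bound on gaps. It also does not exclude two global eigenvalues with sum zero, so the bounded-degree analogue of the singular value problem in \cite{Han} remains open.
\end{remark}

We record two consequences. For fixed $k$, let $\nu_k$ be the limit of the empirical eigenvalue distribution of $A_n$.

\begin{corollary}\label{cor1}
Fix $k\ge k_0$. The number of distinct eigenvalues of $A_n$, divided by $n$, converges in probability to $1-\sum_\lambda\nu_k(\{\lambda\})$.
\end{corollary}

\begin{corollary}\label{cor2}
Fix an integer $t\ge1$ and $\epsilon>0$, and suppose that
\[
(1+\epsilon)\frac{\log n}{t+1}\le k\le(1-\epsilon)\frac{\log n}{t}.
\]
With high probability, the repeated eigenvalues of $A_n$ are exactly the eigenvalues of the trees on at most $t$ vertices.
\end{corollary}

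Both corollaries are proved in Section \ref{sec:left}.

\subsection{The structure of this paper}
The central result is Theorem \ref{level}, which says that the level sets of a global eigenvector are mostly single vertices. Its proof has two parts.
\begin{enumerate}
\item In Section \ref{sec:I} we show that a large space of solutions of the eigenvalue equation has few common zeros in a suitable core of the graph. This holds for all real $\lambda$ simultaneously, including those of linear multiplicity.
\item In Section \ref{sec:II} we use each coincidence $v_i=v_j$ to replace one row of the eigenvalue equation. By part (1), the replaced rows can be chosen to span many edges. The eigenvector can be reconstructed without these edges, and they are then unlikely to satisfy the rows that were dropped.
\end{enumerate}
Section \ref{sec:red} deduces Theorems \ref{main} and \ref{main2}. There the vertex deletion step follows \cite{TV}, the decoupling of a quadratic form follows \cite{CTV}, and the count of algebraic integers of low degree is as in \cite{OW}. Fact \ref{sep} is close in spirit to the pinning argument of \cite{CEGHR}.

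\subsection{Notation and conventions}
We write $G=G(n,p)$, $V=[n]$ and $A=A_n$, and assume $k_0\le k\le(\log n)^8$. The letters $C,c$ denote absolute constants. We put $\gamma=10^{-5}$. The constants $\eta,\beta$ of Lemma \ref{Q} are chosen next, then $k_0$ is taken large, and finally $n\to\infty$. For $W\subset V$, $e(W)$ is the number of edges inside $W$.

Given $\lambda\in\R$, a vector $u$ \emph{satisfies the equation at $i$} if $((A-\lambda)u)_i=0$. We write $E_\lambda=\ker(A-\lambda)$. The symmetric matrix $M_\lambda$ is zero on $E_\lambda$ and inverts $A-\lambda$ on $E_\lambda^\perp$.

For a subspace $\cU\subset\R^V$, the \emph{coordinate at $j$} is the functional $u\mapsto u_j$ on $\cU$. The set of vertices with nonzero coordinate is $\supp\cU$. A set of vertices is \emph{independent for $\cU$} if its coordinates are linearly independent; this never refers to independence in the graph. We fix in every subspace $\cU$ a \emph{generic} vector $v$. This means that $v_j=0$ only if $j\notin\supp\cU$, and $v_j=v_l$ only if the coordinates at $j$ and $l$ are equal.

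\section{Quasi-randomness events for the graph}

Call a nonempty set $T\subset V$ a \emph{cluster} if
\begin{itemize}
\item $|T|\le n/k^6$;
\item no vertex outside $T$ has exactly one neighbour in $T$;
\item $T$ is connected when vertices at distance at most two in $G$ are joined.
\end{itemize}
The next lemma collects routine estimates. It is proved in Section \ref{sec:left}.

\begin{lemma}\label{Q}
There is an absolute constant $\eta\in(0,1/10)$ such that, with $\beta=10^{-5}\eta$, the following hold with high probability.
\begin{itemize}
\item[(Q1)] All degrees are at most $(\log n)^9$, and at most $n/k^9$ vertices have degree less than $k/2$.
\item[(Q2)] If $|W|\le n/k^4$ then $e(W)\le\frac32|W|$. If $|W|\le\beta n$ then $e(W)\le2\beta k|W|$.
\item[(Q3)] If $|W|\ge n/\sqrt k$, then all but at most $\beta n/1000$ vertices outside $W$ have between $p|W|/2$ and $2p|W|$ neighbours in $W$.
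\item[(Q4)] If $u\in\R^V$ and $n/k^6\le|\supp u|\le\eta n$, then $(Au)_i\ne0$ for at least three vertices $i\notin\supp u$.
\item[(Q5)] Every cluster has at most $L$ vertices. Every connected subgraph on at most $L$ vertices has at most one cycle.
\end{itemize}
\end{lemma}

The deterministic statements below are made for graphs with these properties.

\subsection{On the core}
For $K\subset V$, let $K^\circ$ be the set of vertices of $K$ all of whose neighbours lie in $K$. Call $K$ \emph{$a$-stable} if each vertex of $K$ has at least $a$ neighbours in $K^\circ$. A union of $a$-stable sets is $a$-stable.

The \emph{core} $\cC$ is the largest $(k/10)$-stable set. We also use the largest $(k/9)$-stable set $\cC_+$, which satisfies $\cC_+^\circ\subset\cC^\circ$. The purpose of the definition is that the equation at a vertex of $\cC^\circ$ involves only entries in $\cC$. For $U\subset\cC$, let $\partial U$ be the set of vertices of $\cC^\circ\setminus U$ with a neighbour in $U$.

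\begin{lemma}\label{core}
\begin{enumerate}
\item $|V\setminus\cC_+^\circ|\le n/k^6$.
\item Every $U\subset\cC$ satisfies $|U|+|\partial U|\ge\min(100|U|,0.9n)$.
\item If $U\subset\cC$ and $1\le|U|\le n/k^6$, then at least three vertices of $\partial U$ have exactly one neighbour in $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Start with the set $B$ of vertices of degree less than $k/2$. Throughout, let $W$ consist of $B$ and its neighbours. Initially $|W|\le q:=\lceil n/k^8\rceil$. While some vertex outside $B$ has fewer than $k/9$ neighbours outside $W$, add it to $B$.

Each step enlarges $W$ by at most $k/9+1$. After $q$ steps we would have $|W|\le q(k/9+2)\le n/k^6$ and $e(W)\ge qk/4$, contrary to (Q2). So the process stops earlier. At that point $V\setminus B$ is $(k/9)$-stable, with $(V\setminus B)^\circ=V\setminus W$.

(2) The set $W=U\cup\partial U$ spans at least $k|U|/20$ edges. If $|U|\le\beta n/100$, then either $|W|>\beta n\ge100|U|$, or (Q2) gives $|W|\ge|U|/(40\beta)\ge100|U|$. If $|U|>\beta n/100$, then $|W|\ge0.9n$ by (Q3) and part (1).

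(3) Let $W$ consist of $U$ together with $\lceil k/10\rceil$ neighbours in $\cC^\circ$ of each vertex of $U$. Then $|W|\le n/k^4$ and $e(W)\ge k|U|/20$. If the claim fails, then $2(|W|-|U|-2)\le e(W)\le\frac32|W|$. This gives $|W|\le12|U|$, hence $e(W)\le18|U|$, a contradiction.
\end{proof}

\subsection{On vectors of small support}
Let $\Lambda_0$ be the set of eigenvalues of trees and unicyclic graphs on at most $L$ vertices. There are at most $4^t$ unlabelled trees on $t$ vertices, so
\begin{equation}\label{lam0}
|\Lambda_0|\le L^44^L\le n^{\gamma/50}.
\end{equation}

\begin{lemma}\label{support}
Let $\lambda\in\R$.
\begin{enumerate}
\item If $u$ satisfies the equation at all but at most two vertices and does not vanish on $\cC$, then $|\supp u|\ge\eta n$.
\item If a nonzero $u\in E_\lambda$ vanishes on $\cC$, then $u$ is a sum of eigenvectors whose supports are clusters, and $\lambda\in\Lambda_0$.
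\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $U=\cC\cap\supp u$. If $|U|\le n/k^6$, the equation fails at the three vertices given by Lemma \ref{core}(3). So $|\supp u|\ge n/k^6$, and (Q4) applies.

(2) The vector $u$ is a sum of eigenvectors of inclusion-minimal support contained in $V\setminus\cC$. Let $w$ be one of them, with support $T$. No vertex outside $T$ has exactly one neighbour in $T$. If $T$ split into two parts at distance at least three, then the restriction of $w$ to either part would be an eigenvector. Hence $T$ is a cluster. Finally, $\lambda$ is an eigenvalue of each component of $G[T]$, so $\lambda\in\Lambda_0$ by (Q5).
\end{proof}

\subsection{The level set theorem}
Fix a deterministic set $\Lambda\subset\R$ with $|\Lambda|\le n$. Call a pair $(\lambda,g)$ \emph{admissible} in either of two cases:
\begin{itemize}
\item $g=0$, and $E_\lambda$ does not vanish on $\cC$;
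\item $\lambda\in\Lambda$, and $g=e_j-e_l$ lies in the range of $A-\lambda$, where $j\ne l$ belong to $\cC^\circ$.
\end{itemize}
Let $v$ be the generic vector of
\[
\cE(\lambda,g)=\{u:(A-\lambda)u\in\R g\}.
\]
In both cases $v$ does not vanish on $\cC$, so $|\supp v|\ge\eta n$ by Lemma \ref{support}. The \emph{level classes} are the level sets of $v$ in $\cC^\circ$. For $j\in\cC^\circ$, let $\ell(j)$ be the size of the level class of $j$, and put
\[
f(s)=|\{j\in\cC^\circ:\ell(j)\ge s\}|.
\]

\begin{theorem}\label{level}
With high probability, every admissible pair satisfies
\[
f(2)\le nk^{-1/100}\qquad\text{and}\qquad f(s)\le ns^{-\gamma/4}\quad\text{for all integers }s\ge1.
\]
In particular, every level class has at most $n^{1-\gamma/5}$ vertices.
\end{theorem}

The last assertion holds because a class of size $s$ forces $s\le f(s)$. The proof of the theorem occupies the next two sections.

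\section{Verifying the level set theorem I: common zeros}\label{sec:I}

For $\lambda\in\R$ and $Z,H\subset V$, define
\[
\cW(Z,H)=\{u\in\R^V:\ u|_Z=0,\ u\text{ satisfies the equation at every vertex outside }H\}.
\]
For a subspace $\cU$, let $\rk\cU$ be the dimension of the space of restrictions $\{u|_{\cC}:u\in\cU\}$. Eigenvectors on clusters may be very numerous, but they do not contribute to $\rk$.

\subsection{Redundant equations}
The following lemma is the only probabilistic step of this section. It says that many omitted equations cannot hold for free.

\begin{lemma}\label{red}
With high probability there are no $\lambda\in\R$ and sets $Y\subset Z\cap H$, with $|Y|\ge n^{1-\gamma}$ and $|Z|,|H|\le10^4|Y|$, such that every $y\in Y$ has both of the following properties.
\begin{enumerate}
\item All vectors of $\cW(Z,H)$ satisfy the equation at $y$.
\item Some neighbour $z(y)$ of $y$ has a nonzero coordinate on $\cW(Z,H)$, and at most $\sqrt n$ vertices have this same coordinate.
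\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Y,Z,H$ and let $t=|Y|$. Since $z(y)\notin Z$, the $t$ edges $yz(y)$ are distinct. Delete them to obtain a graph $G_0$. The space $\cW(Z,H)$ does not depend on the edges that meet $Y$, so it is determined by $G_0$ and $\lambda$.

Let $x_y$ be the indicator vector of the neighbourhood of $y$ in $G_0$. Consider which of the vectors
\[
e_z,\qquad e_z-e_{z'},\qquad x_y+e_z\qquad(y\in Y,\ z,z'\in V)
\]
are orthogonal to $\cW(Z,H)$. Each of these questions compares the ranks of two matrices with $n$ columns whose entries are affine in $\lambda$. Such a rank is constant outside at most $n$ values of $\lambda$. So for given $G_0$, at most $5n^3$ patterns of answers occur as $\lambda$ ranges over $\R$.

Fix a pattern. By (1), $x_y+e_{z(y)}$ is orthogonal to $\cW(Z,H)$. All vertices $z$ with this property have the same coordinate, so by (2) there are at most $\sqrt n$ possibilities for $z(y)$. Adding $t$ edges multiplies the probability of a graph by at most $(2p)^t$. Summing over $G_0$, the probability for fixed $Y,Z,H$ is at most $5n^3(2p\sqrt n)^t$.

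There are at most $(en^\gamma)^{3\cdot10^4t}$ choices of the three sets. The total is at most $\sum_{t\ge n^{1-\gamma}}5n^3(Ckn^{-1/5})^t=o(1)$.
\end{proof}

From now on we assume this conclusion as well. Call $\cU$ \emph{separated} if every set of vertices with nonzero, mutually proportional coordinates has size at most $\sqrt n$.

\begin{fact}\label{sep}
Every subspace has a separated subspace of codimension at most $\sqrt n$.
\end{fact}

\begin{proof}
As long as there is an offending set, pass to the kernel of its common coordinate. Each step removes more than $\sqrt n$ vertices from the support.
\end{proof}

\begin{lemma}\label{bdry}
Let $\cU\subset\cW(Z,H)$ be separated. Let $Y_0\subset(Z\cap\cC^\circ)\setminus H$ consist of vertices with a neighbour in $\supp\cU$. If $|Y_0|\ge2n^{1-\gamma}$ and $|Z|,|H|\le2000|Y_0|$, then
\[
\rk\cW(Z,H\cup Y_0)-\rk\cU>|Y_0|/2.
\]
\end{lemma}

\begin{proof}
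Suppose not. The equations at $Y_0$ are linear functionals on $\cW(Z,H\cup Y_0)$. They depend only on the restriction to $\cC$, and they vanish on $\cU$. So they span a space of dimension at most $|Y_0|/2$.

Remove from $Y_0$ the vertices of a basis of this space, and let $Y$ be the set that remains. Then $|Y|\ge|Y_0|/2$, and all vectors of $\cW(Z,H\cup Y)$ satisfy the equations at $Y$. This space contains $\cU$, so a neighbour in $\supp\cU$ has property (2) of Lemma \ref{red}. This contradicts that lemma.
\end{proof}

\subsection{Deleting vertices of the core}
The space $\cW(X,X)$ is the $\lambda$-eigenspace of $G-X$. By interlacing, each deleted vertex could raise the multiplicity by one. Inside the core the increase is much slower.

\begin{lemma}\label{mult}
For all $\lambda\in\R$ and $X\subset\cC$ we have $\rk\cW(X,X)\le|X|/10+n^{1-\gamma/2}$.
\end{lemma}

\begin{proof}
Choose $X\subset\cC$ to maximize $\rk\cW(X,X)-|X|/10$, and suppose that the maximum exceeds $n^{1-\gamma/2}$. Put $r=\rk\cW(X,X)$ and $m=\lfloor r/100\rfloor$. Then $r\ge n^{1-\gamma/2}$ and $|X|\le10r$. By maximality,
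\begin{equation}\label{maxi}
\rk\cW(X\cup Y,X\cup Y)\le r+|Y|/10\qquad\text{for all }Y\subset\cC.
\end{equation}
Choose disjoint edges $y_1z_1,y_2z_2,\dots$ greedily, with $y_i\in\cC^\circ$, keeping the set of all endpoints independent for $\cW(X,X)$.

\textbf{Case 1: we find $m$ edges.} Let $Y=\{y_1,\dots,y_m\}$ and $\cU_0=\cW(X\cup Y,X)$. We claim that $\cW(X\cup Y,X\cup Y)=\cU_0$. Indeed, let $w\in\cW(X\cup Y,X\cup Y)$. For every $u\in\cW(X,X)$,
\[
0=\langle w,(A-\lambda)u\rangle=\sum_{y\in Y}((A-\lambda)w)_y\,u_y .
\]
Since $Y$ is independent, $w$ satisfies the equations at $Y$, which proves the claim.

Let $\cU\subset\cU_0$ be given by Fact \ref{sep}. The $z_i$ are independent for $\cU_0$, so at least $m-\sqrt n$ of them lie in $\supp\cU$. Let $Y_0$ consist of the corresponding $y_i$. By the claim,
\[
\rk\cW(X\cup Y,X\cup Y_0)-\rk\cU\le\sqrt n.
\]
This contradicts Lemma \ref{bdry} with $Z=X\cup Y$ and $H=X$.

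\textbf{Case 2: the process stops earlier.} Let $\cU_0\subset\cW(X,X)$ consist of the vectors that vanish at all chosen endpoints. Let $\cU\subset\cU_0$ be given by Fact \ref{sep}, and put $T=\cC\cap\supp\cU$. Then $|T|\ge\rk\cU\ge0.9r$.

Consider the graph on $T$ formed by the edges of $G$ with an endpoint in $\cC^\circ$. Since the process has stopped, the two ends of such an edge have proportional coordinates. Hence each component of this graph has at most $\sqrt n$ vertices.

If $|T|>n/1000$, we can split the components into two groups, each containing at least $n/4000$ vertices of $\cC^\circ$. No edge joins these two sets of vertices, contrary to (Q3). Thus $r\le n/900$.

If $\partial T\setminus X$ contained a set $Y_0$ of size $r$, then \eqref{maxi} would give
\[
\rk\cW(X\cup Y_0,X\cup Y_0)-\rk\cU\le0.2r,
\]
contrary to Lemma \ref{bdry}. Thus $|\partial T|\le11r$.

Finally, take a union $U$ of components with $r/2\le|U|\le r$. Then $\partial U\subset\partial T$, so $|U|+|\partial U|\le12r$. This contradicts Lemma \ref{core}(2).
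\end{proof}

\subsection{Large solution spaces have few zeros}

\begin{proposition}\label{zeros}
Let $\lambda\in\R$ and $H\subset\cC$, where $N=|H|$ satisfies $n^{1-\gamma/4}\le N\le\beta n/10$. If $\cU\subset\cW(\emptyset,H)$ and $\rk\cU\ge N/4$, then
\[
|\cC^\circ\setminus\supp\cU|\le5N.
\]
\end{proposition}

\begin{proof}
By Fact \ref{sep} we may assume instead that $\cU$ is separated and $\rk\cU\ge N/5$. Put $T=\cC\cap\supp\cU$, so that $|T|\ge N/5$.

Suppose that $\partial T\setminus H$ contains a set $Y_0$ of size $3N$. Requiring a vector to vanish on $H$ lowers $\rk$ by at most $N$. So by Lemma \ref{mult},
\[
\rk\cW(Y_0,H\cup Y_0)\le N+\rk\cW(H\cup Y_0,H\cup Y_0)\le1.4N+n^{1-\gamma/2}\le|Y_0|/2.
\]
This contradicts Lemma \ref{bdry}. Hence $|\partial T|\le4N$.

Since $|T|+4N<100|T|$, Lemma \ref{core}(2) gives $|T|+4N\ge0.9n$. Let $F=\cC^\circ\setminus(T\cup\partial T)$. No vertex of $F$ has a neighbour in $T$, so $\partial F\subset\partial T$. Also $|F|+4N<0.9n$. Lemma \ref{core}(2) now gives $99|F|\le4N$. Therefore $|\cC^\circ\setminus T|\le|F|+|\partial T|\le5N$.
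\end{proof}

\section{Verifying the level set theorem II: reconstruction}\label{sec:II}

Suppose that $G$ satisfies Lemmas \ref{Q} and \ref{red}, and that an admissible pair $(\lambda,g)$ violates Theorem \ref{level}. Write $\cE=\cE(\lambda,g)$, with generic vector $v$. We show that $G$ then belongs to a family of graphs of total probability $o(1)$.

\subsection{Initial reductions}
We find integers $N,s,s'$ and sets $H,R\subset\cC^\circ$ with the following properties.
\begin{itemize}
\item[(a)] We have $|H|=N$ and $n^{1-\gamma/4}\le N\le\beta n/10$. Each level class meeting $H$ has at least $s\ge2$ vertices, and all but at most one of these classes are contained in $H$.
\item[(b)] We have $|R|\ge\eta n/2$ and $R\cap\supp g=\emptyset$. On $R$, the vector $v$ is nonzero and takes each value at most $s'$ times.
\end{itemize}

\textbf{Case I: $f(2)>nk^{-1/100}$.} Put $N=\lceil nk^{-1/100}\rceil$. Fill $H$ with level classes in decreasing order of size, truncating the last one. Let $s=s'$ be the size of this last class before truncation. Obtain $R$ from $\cC^\circ\cap\supp v$ by removing $\supp g$ and all earlier classes. Since $|\supp v|\ge\eta n$, property (b) holds.

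\textbf{Case II: $f(2)\le nk^{-1/100}$, but $f(s)>ns^{-\gamma/4}$ for some $s$.} Then $k^2<s\le n$. Put $N=\lceil ns^{-\gamma/4}\rceil$ and fill $H$ with classes of size at least $s$. Take $s'=1$, and let $R$ consist of the vertices $j\in(\cC^\circ\cap\supp v)\setminus\supp g$ with $\ell(j)=1$.

In both cases put $m=\lfloor N/50\rfloor$ and $\alpha=n/N$. The number of classes meeting $H$ is at most $\min(N/2+1,n/s)$. Choose a representative in $H$ from each of them. For every other $h\in H$, with representative $h^*$, call $e_h-e_{h^*}$ a \emph{difference vector}.

There are at least $N/2-1$ difference vectors, and they are linearly independent. Since $v$ is generic, they are orthogonal to $\cE$, and hence to $E_\lambda\subset\cE$. Let $\cU$ be the image of their span under $M_\lambda$. Then $\cU\subset\cW(\emptyset,H)$.

If $u\in\cU$ vanishes on $\cC$, then it also satisfies the equations at $H\subset\cC^\circ$. So $u\in E_\lambda\cap E_\lambda^\perp=\{0\}$. Thus
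\begin{equation}\label{rkU}
\rk\cU=\dim\cU\ge N/2-1.
\end{equation}

\subsection{Choosing the rows to omit}

\begin{lemma}\label{choose}
There are disjoint sets $S_1\subset R$ and $S_2\subset\cC^\circ\setminus\supp g$ such that:
\begin{enumerate}
\item $S=S_1\cup S_2$ is independent for $\cU$;
\item $|S_1|=m$ and $G[S_1]$ is connected;
\item $|S_2|=8m$ in Case I, and $S_2=\emptyset$ in Case II;
\item each vertex of $S_2$ has between $pm/2$ and $2pm$ neighbours in $S_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $S\subset\cC^\circ$, let $\cl(S)$ be the set of vertices of $\cC^\circ$ whose coordinate on $\cU$ lies in the span of the coordinates at $S$. Apply Proposition \ref{zeros} to the vectors of $\cU$ that vanish on $S$. By \eqref{rkU},
\begin{equation}\label{closure}
|\cl(S)|\le5N\qquad\text{whenever }|S|\le N/5.
\end{equation}

Splitting $R$ into halves and using (Q3), we get $e(R)\ge p|R|^2/10\ge\eta k|R|/20$. So some nonempty $R'\subset R$ induces a graph of minimum degree at least $\eta k/20$. By (Q2), $|R'|>\beta n>5N$.

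We grow an independent set $S\subset R'$ one vertex at a time, as a union of connected pieces. If the current piece has a neighbour in $R'\setminus\cl(S)$, add that neighbour to it. Otherwise declare the piece finished, and start a new one at any vertex of $R'\setminus\cl(S)$. Stop when $|S|=2m$.

The finished pieces and all their neighbours in $R'$ lie in $\cl(S)$. If these pieces had at least $m$ vertices in total, then
\[
e(\cl(S))\ge\eta km/40>10\beta kN,
\]
contrary to (Q2) and \eqref{closure}. So the last piece has at least $m$ vertices. Let $S_1$ consist of its first $m$ vertices.

In Case I we have $m\ge n/\sqrt k$. By (Q3), at least $n/2$ vertices of $\cC^\circ\setminus\supp g$ have the number of neighbours in $S_1$ required in (4). Since $9m\le N/5$, the bound \eqref{closure} lets us add $8m$ of them to $S_1$, one at a time, while keeping the set independent.
\end{proof}

Because $S$ is independent, we can select exactly $|S|$ difference vectors, forming the columns of a matrix $\Delta$, so that the rows of $M_\lambda\Delta$ indexed by $S$ form an invertible matrix.

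\begin{lemma}\label{recon}
The data $S,\Delta,g$, together with the edges of $G$ not contained in $S$, determine a list of at most $n$ pairs that includes $(\lambda,v)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{identity}
\cE=\{w:\ (A-\lambda)w\in\R g+\R^S,\ \Delta^Tw=0\},
\end{equation}
where $\R^S$ denotes the vectors supported on $S$. The inclusion of $\cE$ in the right side is clear. Conversely, suppose that $(A-\lambda)w=ag+z$ with $z\in\R^S$, and that $\Delta^Tw=0$. Choose $w_0\in\cE$ with $(A-\lambda)w_0=g$. Then $z=(A-\lambda)(w-aw_0)$, so
\[
(M_\lambda\Delta)^Tz=\Delta^T(w-aw_0)=0.
\]
The choice of $\Delta$ forces $z=0$, which proves \eqref{identity}.

The right side of \eqref{identity} does not involve the edges inside $S$. So the given data and $\lambda$ determine $\cE$, and hence $v$. If $g\neq0$, then $\lambda\in\Lambda$ and we are done.

If $g=0$, let $P(t)$ be the square matrix formed by the rows of $A-t$ outside $S$ and the rows of $\Delta^T$. It is determined by the given data, and $\det P(\lambda)=0$. When $t$ is not an eigenvalue of $A$, the matrix $P(t)$ is invertible exactly when the rows of $(A-t)^{-1}\Delta$ indexed by $S$ form an invertible matrix. The columns of $\Delta$ are orthogonal to $E_\lambda$, so $(A-t)^{-1}\Delta\to M_\lambda\Delta$ as $t\to\lambda$. Therefore $\det P$ is not the zero polynomial, and $\lambda$ is one of its at most $n$ roots.
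\end{proof}

\subsection{The probability of the omitted rows}
We use two classical inequalities. Write $Q(X)=\sup_b\PP(X=b)$, and let $X_1,\dots,X_d$ be independent real random variables with finite support. The Kolmogorov--Rogozin inequality \cite{Rog} states that
\begin{equation}\label{KR}
Q(X_1+\dots+X_d)\le C\Big(\sum_i(1-Q(X_i))\Big)^{-1/2}.
\end{equation}
If the variables are identically distributed and $Q(X_1)\le1/2$, Kesten's inequality \cite{Kes} gives
\begin{equation}\label{Kes}
Q(X_1+\dots+X_d)\le C\,Q(X_1)/\sqrt d.
\end{equation}

\begin{lemma}\label{prob}
Fix disjoint sets $S_1,S_2$ with $|S_1|=m\ge n^{1-\gamma}$, and real numbers $v_i,b_i$ for $i\in S=S_1\cup S_2$. Suppose that on $S_1$ the values $v_i$ are nonzero and each occurs at most $s'$ times. The probability that $G[S]$ has properties \textup{(2)} and \textup{(4)} of Lemma \ref{choose}, and that
\begin{equation}\label{rows}
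\sum_{j\in S}A_{ij}v_j=b_i\qquad\text{for all }i\in S,
\end{equation}
is at most
\[
n\,(8ps')^m\left(\frac{Cs'}{m\sqrt{pm}}\right)^{|S_2|}.
\]
\end{lemma}

\begin{proof}
First reveal the edges inside $S_2$. The conditions at the vertices of $S_2$ then concern their neighbourhoods in $S_1$, which are independent.

If $s'>m/2$, then by \eqref{KR} each of these conditions has probability at most $C/\sqrt{pm}$, which suffices. If $s'\le m/2$, condition on the number $d\in[pm/2,2pm]$ of neighbours. Since $d^2=o(m)$, we may replace sampling without replacement by independent sampling, at the cost of a factor $2$. Then \eqref{Kes} gives the bound $Cs'/(m\sqrt{pm})$.

Now condition on all edges that meet $S_2$. A connected graph on $S_1$ is the disjoint union of a spanning tree and a remainder $F_0$. Given $F_0$, the equations \eqref{rows} prescribe, for each $i\in S_1$, the sum of $v_j$ over the tree neighbours of $i$. There are at most $4^m$ possible degree sequences for the tree.

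Given the degrees, take the least leaf. Its prescribed sum is the value of $v$ at its neighbour, so there are at most $s'$ choices for that neighbour. Delete the leaf, update the degrees and sums, and repeat. Thus at most $4^m(s')^{m-1}$ trees are compatible with $F_0$.

Adding a tree multiplies the probability of $F_0$ by at most $(2p)^{m-1}$. Summing over $F_0$ gives $4^m(2ps')^{m-1}\le n(8ps')^m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
Fix the case and the numbers $N,s,s'$. To specify $S_1,S_2,\Delta$, we choose four sets of size at most $N$: the sets $S_1$ and $S_2$, the set of representatives, and the set of vertices $h$ used in $\Delta$. We then assign to each such $h$ one of at most $n/s$ representatives. Since $N\le51m$, the number of choices is at most
\[
(e\alpha)^{4N}(n/s)^{|S|}\le(e\alpha)^{204m}(n/s)^{|S|}.
\]
There are at most $n^2$ choices of $g$.

Fix all these choices and reveal the edges not contained in $S$. By Lemma \ref{recon} there are at most $n$ candidates for $(\lambda,v)$. We keep those for which $v$ is nonzero on $S_1$ and takes each value there at most $s'$ times. Since $S\cap\supp g=\emptyset$, the vector $v$ must satisfy the equations at $S$. These have the form \eqref{rows} with known right sides, so Lemma \ref{prob} applies.

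In Case I we have $s'=s$ and $\alpha\le k^{1/100}$. The probability is at most
\[
n^C\Big[(e\alpha)^{204}\cdot8k\cdot\big(C\alpha^{3/2}k^{-1/2}\big)^8\Big]^m\le n^C\big[C\alpha^{216}k^{-3}\big]^m\le n^C2^{-m}.
\]
In Case II we have $s'=1$, $\alpha\le s^{\gamma/4}$ and $k<\sqrt s$. The probability is at most
\[
n^C\big[(e\alpha)^{204}\cdot8k/s\big]^m\le n^C\big[Cs^{51\gamma-1/2}\big]^m\le n^C2^{-m}.
\]
Since $m\ge n^{1-\gamma}$, the sum over $N,s,s'$ is $o(1)$.
\end{proof}

\section{Reducing multiplicities to one-vertex estimates}\label{sec:red}

Take $c=\gamma/50$ in Theorem \ref{main2}, and enlarge the given set $\Lambda$ so that it contains $\Lambda_0$. (For Theorem \ref{main} alone, take $\Lambda=\Lambda_0$.) By \eqref{lam0}, $|\Lambda|\le2n^{\gamma/50}$. Let $\cG$ be the set of graphs that satisfy Lemma \ref{Q} and Theorem \ref{level} for this $\Lambda$. The preceding sections apply equally to $G(n-1,p)$, and we use the same symbol $\cG$ for graphs on $n-1$ vertices.

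\subsection{Linear and quadratic anticoncentration}
In this subsection $G'\in\cG$ is a fixed graph on $n-1$ vertices, and $\cC$, $E_\lambda$, $M_\lambda$ refer to $G'$. Let $x$ have independent Bernoulli$(p)$ entries. Call $x$ \emph{regular} if it has at least $k/10$ ones in $\cC^\circ$ and at most $(\log n)^9$ ones in total.

\begin{lemma}\label{lin}
The probability that $x$ is regular and orthogonal to some eigenspace $E_\lambda$ that does not vanish on $\cC$ is $O((\log n)^{-1/4})$.
\end{lemma}

\begin{proof}
First fix $\lambda$, and let $v$ be generic in $E_\lambda$. Suppose that $x$ is regular and $\langle x,v\rangle=0$. Choose a power of two $s$ such that the median of $\ell$ over the ones of $x$ in $\cC^\circ$ lies in $[s,2s)$. At least $k/20$ of these ones have $\ell<2s$, and at least $k/20$ have $\ell\ge s$.

Remove a one $z$ of the first kind, and put $x'=x-e_z$. Given $x'$, the relation $v_z=-\langle x',v\rangle$ leaves fewer than $2s$ choices of $z$. Also $x'$ has at least $k/21$ ones in the set $\{\ell\ge s\}$. Each $x$ arises in this way at least $k/20$ times. Therefore
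\[
\PP(x\text{ regular},\ \langle x,v\rangle=0)\le\sum_s\frac{20}{k}\cdot2p\cdot2s\cdot\PP\big(\operatorname{Bin}(f(s),p)\ge k/21\big).
\]
By Theorem \ref{level}, once $s$ exceeds an absolute constant the last probability is at most $(60s^{-\gamma/4})^{k/21}\le s^{-2}$. The sum is thus $O(1/n)$.

The vector $x$ is rational, and $E_\lambda$ has a basis defined over $\mathbb Q(\lambda)$. So both conditions on $\lambda$ in the lemma are invariant under Galois conjugation. It remains to count conjugacy classes of eigenvalues.

Put $D=(\log n)^{1/4}$. At most $n/D$ classes have degree greater than $D$. The remaining minimal polynomials are monic integer polynomials of degree at most $D$ whose roots have modulus at most $(\log n)^9$. There are $\exp(O(D^2\log\log n))=n^{o(1)}$ of these. A union bound over the $O(n/D)$ classes finishes the proof.
\end{proof}

\begin{lemma}\label{quad}
If $\lambda\in\Lambda$ and $E_\lambda$ vanishes on $\cC$, then
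\[
\PP(x\text{ regular},\ x^TM_\lambda x=-\lambda)\le Cn^{-\gamma/20}.
\]
\end{lemma}

\begin{proof}
Write $M=M_\lambda$. Condition on the entries of $x$ outside $\cC^\circ$, on the number of ones in $\cC^\circ$, and on the positions of all but two randomly chosen ones in $\cC^\circ$. In terms of the two remaining positions $j,j'$, the equation reads
\[
M_{jj'}=a_j+a_{j'}
\]
for some fixed vector $a$. Up to a constant factor, we may take $j,j'$ to be independent and uniform on $\cC^\circ$. Let $\theta$ be the probability of the equation in that case.

Let $l,l'$ be further independent uniform vertices of $\cC^\circ$. Two applications of the Cauchy--Schwarz inequality give
\[
\theta^4\le\PP(M_{jj'}-M_{lj'}=M_{jl'}-M_{ll'})=\PP(u_{j'}=u_{l'}),\qquad u=M(e_j-e_l).
\]
Suppose that $j\ne l$. Since $E_\lambda$ vanishes on $\cC$, the pair $(\lambda,e_j-e_l)$ is admissible, and $\cE(\lambda,e_j-e_l)=E_\lambda+\R u$. Its level classes are the level sets of $u$ in $\cC^\circ$. By Theorem \ref{level}, $\theta^4\le Cn^{-\gamma/5}$.
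\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
For $i\in V$, let $x^{(i)}$ be the column of $A$ at $i$ with the diagonal entry removed. It is independent of $G-i$. Call $i$ a \emph{witness} if $G-i\in\cG$, the vector $x^{(i)}$ is regular for $G-i$, and one of the following holds:
\begin{itemize}
\item[(A)] $x^{(i)}$ is orthogonal to an eigenspace of $G-i$ that does not vanish on the core of $G-i$;
\item[(B)] for some $\lambda\in\Lambda$, the space $E_\lambda(G-i)$ vanishes on the core of $G-i$, and $(x^{(i)})^TM_\lambda(G-i)\,x^{(i)}=-\lambda$.
\end{itemize}
By Lemmas \ref{lin} and \ref{quad} and the bound on $|\Lambda|$, a given vertex is a witness with probability $o(1)$. By Markov's inequality, the following three statements hold with high probability:
\begin{itemize}
\item $G\in\cG$;
\item at most $n/10$ vertices are witnesses;
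\item at most $n/10$ vertices $i$ have $G-i\notin\cG$.
\end{itemize}
We work on this event.

Let $\lambda$ be an eigenvalue of $G$. If $E_\lambda$ vanishes on $\cC$, then $\lambda$ is local and lies in $\Lambda_0$, by Lemma \ref{support}(2) and (Q5). Suppose from now on that $E_\lambda$ does not vanish on $\cC$. We show that $\lambda\notin\Lambda$ and that $\lambda$ is simple.

The common zeros of $E_\lambda$ in $\cC^\circ$ form one level class, so there are at most $n^{1-\gamma/5}$ of them. Hence at least $n/2$ vertices $i$ satisfy
\[
i\in\cC_+^\circ\cap\supp E_\lambda,\qquad G-i\in\cG.
\]
One of these is not a witness. Fix it, and write $x=x^{(i)}$.

The set $\cC_+\setminus\{i\}$ is $(k/9-1)$-stable in $G-i$. So every vertex of $\cC_+^\circ\setminus\{i\}$ lies in $\cC^\circ(G-i)$. The vertex $i$ has at least $k/9$ neighbours in $\cC_+^\circ$, so $x$ is regular for $G-i$. Thus both (A) and (B) fail.

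Choose $w\in E_\lambda$ with $w_i=1$. Let $w'$ be its restriction to $V\setminus\{i\}$, and let $A'$ be the adjacency matrix of $G-i$. Then
\[
(A'-\lambda)w'=-x,\qquad\langle x,w'\rangle=\lambda.
\]
It follows that $x\perp E_\lambda(G-i)$ and $x^TM_\lambda(G-i)\,x=-\lambda$. Since (A) fails, $E_\lambda(G-i)$ vanishes on the core of $G-i$. Since (B) fails, $\lambda\notin\Lambda$.

Suppose that $\dim E_\lambda\ge2$. Then some nonzero $u\in E_\lambda$ has $u_i=0$, and its restriction belongs to $E_\lambda(G-i)$. As $\lambda\notin\Lambda_0$, Lemma \ref{support} gives $|\supp u|\ge\eta n$. So $u$ cannot vanish on the core of $G-i$, a contradiction.

Thus $\lambda$ is simple. By Theorem \ref{level}, its eigenvector takes at least
\[
|\cC^\circ|-f(2)\ge(1-2k^{-1/100})n
\]
distinct values. So $\lambda$ is global and lies outside $\Lambda$, which proves both theorems.
\end{proof}

\section{Remaining technical proofs}\label{sec:left}

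\subsection{Proof of Lemma \ref{Q}}

(Q1) The bound on the maximum degree follows from the Chernoff inequality. The number of vertices of degree less than $k/2$ has mean at most $ne^{-k/10}$. Changing one edge alters this number by at most $2$, so its variance is $O(kn)$ by the Efron--Stein inequality. Now apply Chebyshev's inequality.

(Q2) The probability that some set of size $w$ spans at least $aw$ edges is at most
\[
\Big(\frac{en}{w}\Big)^w\Big(\frac{epw}{2a}\Big)^{aw}.
\]
For $a=3/2$ this is at most $(Ck^{3/2}(w/n)^{1/2})^w$, whose sum over $w\le n/k^4$ is $o(1)$. For $a=2\beta k$ and $w\le\beta n$ it is at most $(w/(2\beta n))^w$, whose sum is also $o(1)$.

(Q3) For fixed $W$, the vertices outside $W$ violate the condition independently, each with probability at most $2e^{-\sqrt k/8}$. The union bound is $4^n(2e^{-\sqrt k/8})^{\beta n/1000}=o(1)$.

(Q4) Let $w$ be a fixed vector with $t$ nonzero entries, and let $x$ have independent Bernoulli$(p)$ entries. We claim that
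\begin{equation}\label{avoid}
\PP(\langle x,w\rangle=0)\le1-c\min(pt,1).
\end{equation}
Condition on all entries of $x$ except $t'=\min(t,\lfloor1/p\rfloor)$ of those in $\supp w$. The remaining partial sum is zero when none of these entries equals one, and nonzero when exactly one does. Both events have probability at least $cpt'$, which gives \eqref{avoid}.

Now fix the support $T$ of $u$, of size $t$, and two exceptional vertices outside $T$. Reveal the other rows of $A$ outside $T$, restricted to $T$, one at a time. Keep track of their common kernel in $\R^T$. At most $t$ rows reduce this kernel. If $u$ exists, the kernel always contains a vector with support $T$, and every other row must be orthogonal to that vector. By \eqref{avoid}, the probability for a given $t$ is at most
\[
n^2(en/t)^{2t}\exp(-c\min(kt,n)).
\]
For $n/k^6\le t\le n/k$ this is at most $n^2e^{-ckt/2}$, because $k$ is large. For $n/k\le t\le\eta n$ it is at most $n^2e^{-cn/2}$, if $\eta$ is a small enough absolute constant.

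(Q5) A cluster $T$ of size $t$ becomes connected in $G$ after adding $h\le t-1$ further vertices. Choose these vertices and a spanning tree. Each of the remaining vertices must avoid having exactly one neighbour in $T$. Since $t\le n/k^6$, the expected number of clusters of size $t$ is at most
\begin{align}
&\sum_{h<t}\binom n{t+h}2^{t+h}(t+h)^{t+h-2}p^{t+h-1}\big(1-tp(1-p)^{t-1}\big)^{n-2t}\notag\\
&\qquad\le n\,(100k^2e^{-k})^t\le ne^{-kt/2}.\label{clusters}
\end{align}
The sum of this over $t>L$ is $O(n^{-1/2})$.

The expected number of connected subgraphs with $t\le L$ vertices and $t+1$ edges is at most
\[
\sum_{t\le L}\binom ntt^{t+2}p^{t+1}\le L^3(ek)^Lk/n=o(1),
\]
because $(ek)^L\le\sqrt n$. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $m_\lambda=\dim E_\lambda$. We use the known fact that, for fixed $k$ and each fixed $\lambda$, the ratio $m_\lambda/n$ converges in probability to $\nu_k(\{\lambda\})$; see \cite{ATV,S20}. Put $a=\sum_\lambda\nu_k(\{\lambda\})$. We must show that
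\[
\frac1n\sum_\lambda(m_\lambda-1)_+\to a
\]
in probability. The lower bound follows by restricting the sum to finitely many atoms.

For the upper bound, fix $R$. The finitely many eigenvalues of graphs on at most $R$ vertices contribute at most $a+o(1)$. By the proof of Theorem \ref{main}, every other repeated eigenvalue has an eigenspace spanned by vectors whose supports are clusters of size greater than $R$.

These eigenspaces are mutually orthogonal. So their total dimension is at most the number of vertices covered by such clusters. By \eqref{clusters}, the expectation of this number is at most $n\sum_{t>R}te^{-kt/2}$. Letting $R\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By the first inequality in \eqref{clusters}, with high probability there is no cluster with more than $t$ vertices. If a cluster of bounded size induces a cycle, there is an edge beyond the spanning tree used in \eqref{clusters}. This contributes a further factor $O(p)$, so the expected number of such clusters tends to zero.

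Hence every repeated eigenvalue is an eigenvalue of a tree on at most $t$ vertices. Conversely, when $k\le(1-\epsilon)t^{-1}\log n$, each such tree occurs at least twice as a component with high probability \cite{ER}.
\end{proof}

\end{document}
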